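\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath,mathrsfs}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Def}[Theorem]{Definition}
\newtheorem{Lem}[Theorem]{Lemma}
\newtheorem{Prop}[Theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\sK}{\mathscr{K}}
\newcommand{\act}{\triangleright}
\newcommand{\Tr}{\mathrm{Tr}}

\begin{document}

\title{The comonoidal W$^*$-Morita class of quantum $SU(2)$,\\ and quantum de Sitter groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We classify the locally compact quantum groups which are comonoidally W$^*$-Morita equivalent to $SU_q(2)$, for $0<q<1$. They correspond to the weighted graphs whose random walk almost surely escapes along a ray. The three known examples form the complete list precisely when $q^4+q^6\geq 1$, and for $q<1/2$ there is a continuum of new ones. For an arbitrary compact simple Lie group, we determine which non-compact real forms can be reached from its $q$-deformation by a Galois co-object: these are exactly the forms $\mathfrak{so}(2n,1)$. In particular, we obtain locally compact quantum versions of the even de Sitter groups.
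\end{abstract}

\section*{Introduction}

A coaction of a von Neumann bialgebra $(M,\Delta_M)$ on a type $I$-factor is the quantum counterpart of a projective representation. De Commer showed in \cite{DC1} that its `multiplier' is a \emph{Galois co-object} $(N,\Delta_N)$. This is the upper right corner of a linking weak von Neumann bialgebra with diagonal corners $(P,\Delta_P)$ and $(M,\Delta_M)$. We call $(P,\Delta_P)$ the \emph{reflection} of $M$ across $N$. The reflections of $M$ are exactly the von Neumann bialgebras comonoidally W$^*$-Morita equivalent to $M$. By the main theorem of \cite{DC1}, which rests on \cite{DC2}, they are locally compact quantum groups (\cite{KV}) as soon as $M$ is one.

The interest of this construction is that a compact quantum group can have non-compact reflections. For $SU_q(2)$, the standard Podle\'s sphere leads to Woronowicz' group $\widetilde{E}_q(2)$ (\cite{DC4}), and the quantum projective plane leads to the group $\widetilde{SU}_q(1,1)$ of Koelink and Kustermans (\cite{DC5}, \cite{KK}). Two questions then present themselves. Are there other reflections of $SU_q(2)$? And can one deform non-compact Lie groups of higher dimension in this way, as is hoped for in \cite{DC1}? We answer both questions.

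Throughout, $0<q<1$ and $\beta=q+q^{-1}$. By a theorem of De Commer and Yamashita (\cite{DY2}), the ergodic coactions of $SU_q(2)$ are classified, up to equivariant Morita equivalence, by the following graphs.

\begin{Def} A \emph{$q$-graph} is a connected oriented graph with weights $w_f>0$ on its edges, such that the weights of the edges leaving any vertex add up to $\beta$, and such that there exists a fixed point free involution $f\mapsto \bar f$ reversing the edges, with $w_fw_{\bar f}=1$. Its \emph{random walk} follows the edge $f$ with probability $w_f/\beta$.

A \emph{tail} is a sequence of distinct vertices, labelled $0,1,2,\ldots$, such that exactly two edges leave each vertex $m\geq 1$, one to $m-1$ and one to $m+1$. The tail is \emph{absorbing} if the random walk, from any starting point, almost surely tends to infinity along it.
\end{Def}

The two examples above come from the line $A_{\infty,\infty}$ with weights $q^{\pm1}$ and from the graph $D_\infty$. The trivial Galois co-object comes from $A_\infty$. Our first result is the following.

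\begin{Theorem}\label{ThA}
\begin{enumerate}
\item A von Neumann algebra with an ergodic coaction of $SU_q(2)$ is a type $I$-factor if and only if the associated $q$-graph has an absorbing tail.
\item The isomorphism classes of $q$-graphs with an absorbing tail are in bijection with each of the following:
\begin{itemize}
\item the Galois co-objects for $SU_q(2)$, up to isomorphism;
\item the unitary $2$-cocycles on $\mathscr{L}^\infty(SU_q(2))$, up to coboundary;
\item the locally compact quantum groups comonoidally W$^*$-Morita equivalent to $SU_q(2)$, up to isomorphism.
\end{itemize}
\item The list consists of $SU_q(2)$, $\widetilde{E}_q(2)$ and $\widetilde{SU}_q(1,1)$ alone if and only if $q^4+q^6\geq 1$. For $q<1/2$ it contains a continuum of quantum groups.
\end{enumerate}
\end{Theorem}

To state the second result, let $G$ be a simply connected compact simple Lie group with simple roots $\alpha_i$. Put
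\[q_i=q^{(\alpha_i,\alpha_i)/2},\qquad a_{ij}=2(\alpha_i,\alpha_j)/(\alpha_i,\alpha_i),\qquad c_i=(q_i^{-1}-q_i)^{-1}.\]
For real vectors $\epsilon',\epsilon$, let $U_q(\epsilon',\epsilon)$ be the $^*$-algebra generated by commuting invertible self-adjoint elements $K_i$, and by $E_i$ and $F_i=E_i^*$, subject to $K_iE_j=q^{(\alpha_i,\alpha_j)}E_jK_i$, the quantum Serre relations, and
\begin{equation}\label{eqU}
E_iF_j-q^{-(\alpha_i,\alpha_j)}F_jE_i=\delta_{ij}\,c_i\,(\epsilon'_i-\epsilon_iK_i^2).
\end{equation}
Up to normalization, these are the algebras of \cite{DC6}. Writing $+$ for $(1,\ldots,1)$, the algebra $U_q(+,+)$ is the compact form $U_q(\mathfrak{g})$. If all $\epsilon_i=\pm1$, then $U_q(\epsilon,\epsilon)$ is the standard deformation of the real form in which $\alpha_i$ is non-compact exactly when $\epsilon_i=-1$. Zero entries give contractions. The algebra $U_q(+,\epsilon)$ is a bi-Galois object linking $U_q(\mathfrak g)$ to $U_q(\epsilon,\epsilon)$.

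We will see that every Galois co-object for $G_q$ is infinitesimally of this form: its projective corepresentations differentiate to $^*$-representations of $U_q(+,\epsilon)$ for a unique $\epsilon$ with entries in $\{1,0,-1\}$. We call $\epsilon$ its \emph{signature}.

\begin{Theorem}\label{ThB}
\begin{enumerate}
\item Let $\epsilon$ be the signature of a Galois co-object for $G_q$. If $\epsilon_i=-1$ and $\epsilon_j\neq0$, then $a_{ij}$ is even.
\item For $G=Spin(2n+1)$ with $n\geq 1$, there is a Galois co-object whose signature is $-1$ at the short simple root and $1$ elsewhere. Its reflection is a non-compact locally compact quantum group whose unitary corepresentations differentiate to $^*$-representations of $U_q(\mathfrak{so}(2n,1))$.
\end{enumerate}
Consequently, the non-compact real forms which occur as signatures are exactly the $\mathfrak{so}(2n,1)$.
\end{Theorem}

For instance, no projective corepresentation of $SU_q(3)$ produces $SU(2,1)$. To our knowledge, the quantum groups in the second part are new for $n\geq2$. They lie outside the complex groups, which are deformed by Drinfeld doubles, and outside the totally positive split real quantum groups treated in \cite{DJM}.

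\emph{Remark:} The sense in which they deform $SO(2n,1)$ is that of Proposition \ref{PropDiff}. We do not compute their unitary duals. In higher rank we also do not classify the Galois co-objects with a given signature.

The general theory of projective corepresentations of compact quantum groups is developed in \cite{DC3}; see \cite{CGM} for recent work. The normal ordering argument in Section 2 is modelled on the Fock space description of KMS states on Toeplitz-type algebras (\cite{LN}), and similar commutation relations appear in \cite{HN}. The way we implement derivations in Section 4 adapts a classical argument for derivations whose domain contains a rank one projection (\cite{BR}).

The paper is organized as follows.

\emph{The first section} recalls how Galois co-objects, ergodic coactions and graphs are related. In \emph{the second section} we attach to a tail a type $I$ summand, and show that its mass is the escape probability. \emph{The third section} contains the proof of Theorem \ref{ThA}. In \emph{the fourth section} we construct the signature and prove the first part of Theorem \ref{ThB}. \emph{The fifth section} treats the de Sitter groups.

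\section{Projective corepresentations and graphs}

\subsection{Galois co-objects and ergodic coactions}

Let $(M,\Delta_M)$ be the von Neumann algebra of a compact quantum group. An ergodic coaction on a von Neumann algebra has a unique invariant state, which is normal and faithful. Its spectral subspaces are finite-dimensional and preserved by the modular group, and they span a dense $^*$-subalgebra, the \emph{core} (\cite{Boc}, \cite{BDV}). Equivariant Morita classes of ergodic coactions correspond to connected module C$^*$-categories over the category of finite-dimensional corepresentations (\cite{DY1}).

Let $N$ be a Galois co-object for $M$. An \emph{$N$-corepresentation} on $H$ is a unitary $\cG\in N\bar\otimes B(H)$ with $(\Delta_N\otimes\iota)\cG=\cG_{13}\cG_{23}$. It implements the coaction $\alpha(y)=\cG^*(1\otimes y)\cG$ on $B(H)$. We use the following facts.
\begin{itemize}
\item Every $N$ has a non-zero $N$-corepresentation. Every coaction on some $B(H)$ is implemented in this way, by an $N$ which is unique up to isomorphism (\cite{DC1}).
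\item The fixed point algebra of $\alpha$ is the commutant of $\cG$. Being the range of a faithful normal conditional expectation, it is atomic. Hence $\cG$ is a direct sum of irreducibles, and $\cG$ is irreducible if and only if $\alpha$ is ergodic.
\item The reflection across $N$ is compact if and only if the irreducible $N$-corepresentations are finite-dimensional (\cite{DC3}).
\end{itemize}

\begin{Lem}\label{LemMor} Isomorphism classes of Galois co-objects for $M$ correspond bijectively to equivariant Morita classes of ergodic coactions on type $I$-factors. The module category attached to $N$ consists of the $N$-corepresentations of finite length.
\end{Lem}

\begin{proof} If $H$ and $H'$ are irreducible $N$-corepresentations, the coaction on $B(H\oplus H')$ is an equivariant Morita equivalence. Conversely, such an equivalence is a coaction on $B(H\oplus H')$ fixing the two projections. It is implemented by an $N$-corepresentation for some $N$, and this corepresentation splits along the projections.

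If $V$ is a finite-dimensional corepresentation, $\cG_{13}V_{12}$ is an $N$-corepresentation on $V\otimes H$. It has finite length because the spectral subspaces of $B(H)$ are finite-dimensional. Any irreducible $H'$ occurs in some $V\otimes H$, since $B(H,H')$ has a non-zero spectral subspace.
\end{proof}

We give $U_q(\mathfrak g)$ the coproduct
\[\Delta(K_i)=K_i\otimes K_i,\qquad\Delta(E_i)=E_i\otimes 1+K_i\otimes E_i,\qquad \Delta(F_i)=F_i\otimes 1+K_i\otimes F_i.\]
The element $K_i$ acts on a vector of weight $\mu$ by $q^{(\alpha_i,\mu)}$. We pair $U_q(\mathfrak g)$ with the function algebra of $G_q$ in such a way that the core of a left coaction becomes a left module $^*$-algebra, with action $\act$. This is only a convention, as $G_q$ is isomorphic to its co-opposite.

\subsection{The algebra of a $q$-graph}

Let now $G=SU(2)$. Write $V_l$ for the irreducible corepresentation of highest weight $l$, and $v_\pm$ for the standard basis of $V=V_1$. Thus $Kv_\pm=q^{\pm1}v_\pm$ and $Ev_-=q^{1/2}v_+$.

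We recall the correspondence of \cite{DY2}. The vertices $j$ of the $q$-graph label the simple objects $X_j$ of the module category. An edge $f$, with source $s(f)$ and target $t(f)$, gives a coisometry $U_f:V\otimes X_{s(f)}\to X_{t(f)}$, and the $U_f$ with $s(f)=j$ decompose $V\otimes X_j$. They can be chosen so that, for suitable signs $\theta_f=-\theta_{\bar f}$ and for $r=q^{-1/2}v_+\otimes v_--q^{1/2}v_-\otimes v_+$,
\[U_g(1\otimes U_f)(r\otimes 1)=\delta_{g,\bar f}\,\theta_f\,w_f^{1/2}.\]

Let $\cB$ be the linking $^*$-algebra of all the $X_j$, with diagonal units $1_j$. The corner $1_j\cB1_j$ is the core of the ergodic coaction at $j$. The algebra $\cB$ is generated by the elements
\[S_f=U_f(v_+\otimes\,\cdot\,),\qquad R_f=U_f(v_-\otimes\,\cdot\,)\]
of $1_{t(f)}\cB1_{s(f)}$. They have weights $1$ and $-1$, with $E\act S_f=0$ and $E\act R_f=q^{1/2}S_f$. The formula for $r$ and the unitarity of $\oplus_f U_f$ give $R_f=\theta_f(qw_f)^{1/2}S_{\bar f}^*$, and then
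\begin{gather}
\sum_{s(f)=j}S_f^*S_f=\sum_{s(f)=j}R_f^*R_f=1_j,\label{R1}\\
S_fS_g^*+q\,\theta_f\theta_g(w_fw_g)^{1/2}S_{\bar f}^*S_{\bar g}=\delta_{fg}1_{t(f)}\qquad\text{if } s(f)=s(g).\label{R2}
\end{gather}
For a path $\gamma=(f_1,\ldots,f_l)$, put $|\gamma|=l$ and $S_\gamma=S_{f_l}\cdots S_{f_1}$. Relation \eqref{R2} moves starred letters to the left. So $\cB$ is spanned by the elements $S_\gamma^*S_{\gamma'}$.

Let $\omega$ be the sum of the invariant states on the corners, and let $\bB$ be the von Neumann completion of $\cB$ with respect to $\omega$. By \eqref{R2} and connectedness, each $1_j$ has central support $1$ in $\bB$.

By invariance, $\iota\otimes\omega$ sends endomorphisms of $W\otimes X_j$ to endomorphisms of $W$, for any corepresentation $W$. In particular $\omega(S_f^*S_g)=\omega(R_f^*R_g)$. Together with \eqref{R2}, this gives
\[\omega(S_f^*S_g)=\delta_{fg}w_f/\beta,\qquad \omega(S_gS_f^*)=\delta_{fg}q^{-1}/\beta.\]
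Different isotypical components, and different weights, are orthogonal. So $S_f$ is an eigenvector of the modular group $\sigma$, with
\begin{equation}\label{KMS}
\sigma_t(S_f)=(qw_f)^{-it}S_f,\qquad \omega(S_f^*y)=qw_f\,\omega(yS_f^*).
\end{equation}
Since $S_fS_f^*+R_fR_f^*=1_{t(f)}$, it follows that
\begin{equation}\label{step}
\omega(q^{-1}S_f^*yS_f+qR_f^*yR_f)=w_f\,\omega(y),\qquad y\in 1_{t(f)}\bB1_{t(f)}.
\end{equation}

\section{Type $I$ summands}

\subsection{The summand attached to a tail}

Consider a tail $0,1,2,\ldots$. Let $w_m$ be the weight of the edge from $m$ to $m+1$, and put $d_m=w_0\cdots w_{m-1}$. Then $d_{m+1}+d_{m-1}=\beta d_m$, so
\[d_m=aq^{-m}+bq^m\qquad\text{with } a\geq0.\]
Let $h_\infty(j)$ be the probability that the walk from $j$ tends to infinity along the tail. If $a=0$, all $w_m$ equal $q$ and $h_\infty=0$. If $a>0$, which is equivalent to $w_0>q$, then $w_m>q$ for all $m$ and $w_m\to q^{-1}$. Hence $h_\infty(m)\to1$. \emph{In this subsection we assume $a>0$.}

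Write $A_m$ and $D_m$ for the elements $S_f$ of the edges $m\to m+1$ and $m\to m-1$. For $m\geq1$, put $y_m=D_m^*D_m=1_m-A_m^*A_m$. By \eqref{R2},
\begin{equation}\label{AD}
A_{m-1}A_{m-1}^*=1_m-qw_{m-1}y_m,\qquad D_mD_m^*=1_{m-1}-qw_{m-1}^{-1}A_{m-1}^*A_{m-1}.
\end{equation}
Let $e_m\leq 1_m$ be the projection onto the kernel of $y_m$.

\begin{Lem}\label{LemVac} The $e_m$ are equivalent minimal projections of $\bB$, and $\omega(e_m)=1-q/w_{m-1}$. The point $0$ is isolated in the spectrum of $y_m$.
\end{Lem}

\begin{proof} As $w_{m-1}>q$, the element $D_mD_m^*$ is invertible in its corner. This gives the last claim. It also shows that the phase $u_m$ of $D_m$ satisfies $u_mu_m^*=1_{m-1}$ and $u_m^*u_m=1_m-e_m$. Like $D_m$, the phase is an eigenvector of $\sigma$. So \eqref{KMS} gives $1-\omega(e_m)=q/w_{m-1}$, and $e_m\neq0$.

By \eqref{AD}, we have $qw_my_{m+1}A_m=A_my_m$. Hence $A_me_m=e_{m+1}A_m$ is a partial isometry from $e_m$ to $e_{m+1}$. Also $D_me_m=0$. Therefore
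\begin{equation}\label{up}
S_\gamma e_m=0\quad\text{unless $\gamma$ runs from $m$ straight up the tail.}
\end{equation}
It follows that each $e_mS_\gamma^*S_{\gamma'}e_m$ is $0$ or $e_m$. So $e_m$ is minimal.
\end{proof}

Let $c$ be the central support of the $e_m$, and write $c\bB=B(H)$ with $H=\oplus_j H_j$. Choose unit vectors $\xi_m$ in the range of $e_m$ with $A_m\xi_m=\xi_{m+1}$. By \eqref{up}, the vectors $S_\gamma^*\xi_m$ span a dense subspace of $H$.

\begin{Prop}\label{PropMass} For every vertex $j$ we have $\omega(c1_j)=h_\infty(j)$.
\end{Prop}

\begin{proof} Put $h(j)=\omega(c1_j)$. By \eqref{R1} and \eqref{step}, $h$ is harmonic for the random walk. The partial isometry $(1-c)u_m$ goes from $(1-c)1_m$ to $(1-c)1_{m-1}$. So \eqref{KMS} gives
\[1-h(m)=\frac{q}{w_{m-1}}(1-h(m-1))=\frac{q^m}{d_m}(1-h(0))\longrightarrow0.\]
Taking expectations of $h$ along the walk, we find $h\geq h_\infty$.

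For the converse, fix $j$ and $r\geq1$, and let $J$ be the set of tail vertices $m\geq r$. Put
\[\Pi_l=\sum S_\gamma^*S_\gamma\leq 1_j,\]
where $\gamma$ runs over the paths of length $l$ from $j$ into $J$. Take $\xi=S_{\gamma_0}^*\xi_m\in H_j$ with $|\gamma_0|=k$, and a path $\gamma$ of length $l$ from $j$. By \eqref{R2}, the vector $S_\gamma\xi$ is a combination of vectors $S_{\gamma_1}^*S_{\gamma_2}\xi_m$ with $|\gamma_1|\leq k$ and $|\gamma_2|\geq l-k$. If it is non-zero, \eqref{up} shows that $\gamma$ ends within distance $k$ of a tail vertex beyond $m+l-k-1$. For large $l$ this forces $\gamma$ to end in $J$, and then $\Pi_l\xi=\xi$ by \eqref{R1}. Hence $c\Pi_l\to c1_j$ strongly, and
\begin{equation}\label{liminf}
\liminf_l\,\omega(\Pi_l)\geq h(j).
\end{equation}

For a corepresentation $W$, let $p_W$ be the projection of $W\otimes X_j$ onto its components $X_m$ with $m\in J$. The operator $(\iota\otimes\omega)(p_W)$ is natural in $W$. On $V_l\subseteq V^{\otimes l}$ it is a scalar, and evaluation at $v_+^{\otimes l}$ shows that this scalar is $\omega(\Pi_l)$.

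Let $\varphi$ be the state on $B(V)$ with density $K^{-1}/\beta$. Iterating \eqref{step}, we see that $(\varphi^{\otimes n}\otimes\omega)(p_{V^{\otimes n}})$ is the probability $\mathbb{P}_n$ that the walk from $j$ is in $J$ at time $n$. Thus
\[\mathbb{P}_n=\sum_l t_{n,l}\,\omega(\Pi_l),\]
where $t_{n,l}$ is the $\varphi^{\otimes n}$-mass of the $V_l$-isotypical part of $V^{\otimes n}$. For fixed $l$ we have $t_{n,l}=O((2/\beta)^n)\to0$. So $\liminf_n\mathbb{P}_n\geq h(j)$ by \eqref{liminf}. Finally, $h_\infty(j)\geq \mathbb{P}_n\inf_{m\geq r}h_\infty(m)$. Letting $n$ and then $r$ tend to infinity gives $h_\infty(j)\geq h(j)$.
\end{proof}

\subsection{Existence of a tail}

\begin{Prop}\label{PropTail} If $\bB$ is a type $I$-factor, then the $q$-graph has a tail with $a>0$.
\end{Prop}

\begin{proof} Write $\bB=B(\oplus_j H_j)$, and let $\rho_j$ be the density of $\omega$ on $H_j$. It is injective and has trace $1$. By \eqref{KMS}, the unitary $\oplus_f U_f$ gives an equivalence
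\begin{equation}\label{spec}
q^{-1}\rho_j\oplus q\rho_j\;\cong\;\bigoplus_{s(f)=j}w_f\,\rho_{t(f)}.
\end{equation}
Let $\lambda_j$ be the largest eigenvalue of $\rho_j$ and $k_j$ its multiplicity. Let $n_j$ be the number of eigenvalues of $\rho_j$ in $[q^2\lambda_j,\lambda_j]$, counted with multiplicity. Put $\chi_f=w_f\lambda_{t(f)}/\lambda_{s(f)}$. Then $\chi_f\leq q^{-1}$ by \eqref{spec}, and hence $\chi_f=\chi_{\bar f}^{-1}\geq q$.

Call $f$ \emph{ascending} if $\chi_f=q^{-1}$. By \eqref{spec}, $k_j$ is the sum of the $k_{t(f)}$ over the ascending edges leaving $j$. So there is an infinite path of ascending edges $f_m:j_m\to j_{m+1}$, and $k_{j_m}$ is non-increasing. After removing an initial segment, $k_{j_m}$ is a constant $k$, and $f_m$ is the only ascending edge leaving $j_m$.

For $j=j_m$ with $m\geq1$, count the eigenvalues $\geq q\lambda_j$ in \eqref{spec}. The left side has $n_{j_m}+k$ of them. On the right, $f_m$ contributes $n_{j_{m+1}}$, the edge $\bar f_{m-1}$ contributes $k$, and every other edge contributes at least one. Therefore
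\[n_{j_{m+1}}\leq n_{j_m}-(\deg j_m-2).\]
After removing another initial segment, all $j_m$ have degree $2$.

The operator $S_{f_m}$ maps the top eigenspace of $\rho_{j_m}$ unitarily onto that of $\rho_{j_{m+1}}$. The maximal torus preserves $\omega$, so it acts on the matrix algebras of these eigenspaces. If a vertex were repeated, such a matrix algebra would contain a unitary of non-zero weight. This is impossible, since the powers of such a unitary are linearly independent. So the $j_m$ form a tail. Finally $d_m=q^{-m}\lambda_{j_0}/\lambda_{j_m}\geq q^{-m}\lambda_{j_0}$, whence $a>0$.
\end{proof}

\subsection{The Hilbert spaces along an absorbing tail}

Assume now that the tail is absorbing, so that $\bB=B(H)$ by Proposition \ref{PropMass}. Let $\rho=\oplus_j\rho_j$ be the density of $\omega$. We implement the torus action on $H$ so that $\xi_m$ has weight $m$. Put
\[z_m=aq^{-m}1_m-d_my_m,\qquad L_m=A_{m-1}D_m,\]
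and let $H_m^+\subseteq H_m$ be the spectral subspace on which $z_m$ is strictly positive.

\begin{Lem}\label{LemFar} Suppose that $b\geq0$ and $m\geq2$.
\begin{enumerate}
\item The vectors $\eta_n=L_m^{*n}\xi_m$ with $n\geq0$ form an orthogonal basis of $H_m^+$, and $z_m\eta_n=aq^{2n-m}\eta_n$.
\item The weights of $H_m$ are at most $m$, and the vectors of weight $>-m$ lie in $H_m^+$.
\item If $b>0$, then $H_m^+\neq H_m$.
\item Let $2k<m$. An element of weight zero in $1_m\cB1_m$ whose isotypical components are among $V_0,\ldots,V_{2k}$ is a polynomial in $z_m$ of degree at most $k$.
\end{enumerate}
\end{Lem}

\begin{proof} From \eqref{AD} and the formula for $d_m$ one finds
\begin{equation}\label{zcomm}
z_mA_{m-1}=q^{-1}A_{m-1}z_{m-1},\qquad z_{m-1}D_m=q^{-1}D_mz_m.
\end{equation}
Consequently
\[z_mL_m=q^{-2}L_mz_m,\qquad L_m^*L_m=\frac{(aq^{-m}-z_m)(bq^m+z_m)}{q\,d_md_{m-1}}.\]

(1) The operator $z_m$ commutes with $\rho_m$, so it is diagonalizable. Its largest eigenvalue is $aq^{-m}$, with eigenspace $\mathbb{C}\xi_m$. On any other eigenspace in $H_m^+$, the operator $L_m$ is injective and multiplies the eigenvalue by $q^{-2}$. So the $\eta_n$ span $H_m^+$. They are non-zero, because $D_m^*$ is injective and, as $qw_{m-1}\leq1$,
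\[A_{m-1}A_{m-1}^*\geq 1_m-y_m=(bq^m+z_m)/d_m.\]

(2) Let $\gamma$ go from $m$ to $m'\geq1$. The vector $S_\gamma^*\xi_{m'}$ has weight $m'-|\gamma|\leq m$. If $\gamma$ visits $0$, this weight is at most $-m$. Otherwise \eqref{zcomm} shows that the vector lies in $H_m^+$.

(3) By \eqref{KMS}, $\rho_m\eta_n=q^{2n}\omega(e_m)\eta_n$. If $H_m^+=H_m$, then $\omega(e_m)=1-q^2$. By Lemma \ref{LemVac} this means $w_{m-1}=q^{-1}$, that is, $b=0$.

(4) For $l\leq m$ we have $V_l\otimes X_m\cong X_{m-l}\oplus X_{m-l+2}\oplus\cdots\oplus X_{m+l}$. So for $l\leq 2k$, the multiplicity of $V_l$ in $1_m\cB1_m$ is one if $l$ is even and zero otherwise. The space in question therefore has dimension $k+1$. It contains the linearly independent elements $1_m,z_m,\ldots,z_m^k$.
\end{proof}

\section{Galois co-objects for $SU_q(2)$}

We first sort the graphs by the sign of $b$.

\begin{Lem}\label{LemTri} A $q$-graph with an absorbing tail is $A_\infty$ if $b<0$, and is $A_{\infty,\infty}$ with weights $q^{\pm1}$ if $b=0$. Besides these two and $D_\infty$, there exists a $q$-graph with an absorbing tail if and only if $q^4+q^6<1$.
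\end{Lem}

\begin{proof} As long as the vertex $0$ has degree $2$, we can extend the tail backwards (note that loops come in pairs). This does not change the sign of $b$.

If the process never stops, the graph is a line, and $d_m>0$ for all $m\in\mathbb{Z}$ gives $b\geq0$. For $b>0$ the walk would escape in the opposite direction with positive probability, so $b=0$. If the process stops at a vertex of degree $1$, the graph is $A_\infty$, with $w_0=\beta>q^{-1}$ and $b<0$.

Otherwise at least two edges leave $0$ away from the tail. Their total weight is $\beta-w_0<q^{-1}$. Any edge has $w_f=w_{\bar f}^{-1}\geq1/\beta$. So $\beta-w_0\geq 2/\beta>q$, which gives $b>0$. If $t(f)$ has degree at least $2$, then $w_{\bar f}\leq\beta-1/\beta$, so $w_f\geq\beta/(\beta^2-1)$. Also $2/\beta>\beta/(\beta^2-1)$. Hence either the graph is $D_\infty$, or
\[\frac1\beta+\frac{\beta}{\beta^2-1}<q^{-1}.\]
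This inequality is equivalent to $q^4+q^6<1$.

Conversely, attach to $0$ one path of length $1$ and one of length $2$. Their weights are forced, with first weights $1/\beta$ and $\beta/(\beta^2-1)$. If the inequality holds, then $w_0>q$, and we can complete this to a $q$-graph by a tail with $a>0$. This tail is absorbing because its complement is finite. The same argument, with $2/\beta<q^{-1}$, applies to $D_\infty$ for every $q$.
\end{proof}

\emph{Remark:} At the threshold, $\beta\approx2.0198$ is the first limit point beyond $2$ of spectral radii of graphs, found by Hoffman (\cite{Hof}).

\begin{Prop}\label{PropCleft} Every Galois co-object for $M=\mathscr{L}^\infty(SU_q(2))$ is cleft, that is, isomorphic to $M$ as a Hilbert W$^*$-module.
\end{Prop}

\begin{proof} By Lemma \ref{LemMor} and Propositions \ref{PropMass} and \ref{PropTail}, the graph of $N$ has an absorbing tail. Let $\cG$ be the $N$-corepresentation on some $H_m$ with $m\geq1$. By Lemma \ref{LemVac}, the rank one projection $e=e_m$ lies in the norm closure of the core. So $\alpha(e)$ lies in the minimal tensor product $C(SU_q(2))\otimes B(H_m)$.

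Recall that $M\cong\mathscr{L}^\infty(\mathbb{T})\bar\otimes B(\ell^2(\mathbb{N}))$ through the standard representations $\pi_\theta$, in which one generator is a weighted shift with weights tending to $1$ and the other is compact. Normalized indicator functions of the intervals $(n,2n]$ tend weakly to zero, while their vector states in $\pi_\theta$ tend to the counit. Slicing $(\pi_\theta\otimes\iota)\alpha(e)$ with these states, we obtain $e\neq 0$ in the limit. So this projection has infinite rank for every $\theta$.

Hence there is $v\in M\bar\otimes B(H_m)$ with $v^*v=1\otimes e$ and $vv^*=\alpha(e)$. Then $\cG v=u\otimes e$ for a unitary $u\in N$.
\end{proof}

\begin{proof}[Proof (of Theorem \ref{ThA}).] (1) An absorbing tail has $a>0$ and gives $c=1$ by Proposition \ref{PropMass}, so $\bB$ is a type $I$-factor. Conversely, if $\bB$ is a type $I$-factor, Proposition \ref{PropTail} gives a tail with $a>0$. Its projection $c$ must be $1$, so $h_\infty=1$.

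(2) The classification of Galois co-objects follows from (1), Lemma \ref{LemMor} and \cite{DY2}. Cleft Galois co-objects up to isomorphism are the same as unitary $2$-cocycles up to coboundary (\cite{DC1}, section 4). So Proposition \ref{PropCleft} gives the second bijection.

It remains to see that the reflection determines the graph. By Lemmas \ref{LemFar} and \ref{LemTri}, every graph other than $A_\infty$ gives infinite-dimensional spaces $H_m$. So only the trivial Galois co-object has a compact reflection.

Suppose that $N_1$ and $N_2$ have isomorphic reflections $P$. Compose the two linking structures to a $3\times3$ linking weak von Neumann bialgebra $Q$ with diagonal $M,P,M$, as in section 2 of \cite{DC1}. Thus $Q_{21}=N_1$ and $Q_{23}=N_2$. The corner $Q_{13}$ is a Galois co-object for $M$ with compact reflection. So it is trivial, and contains a unitary $u$ with $\Delta(u)=u\otimes u$. Right multiplication by $u$ identifies $N_1$ with $N_2$, up to an automorphism of $(M,\Delta_M)$. Such an automorphism preserves the class of $V$, and preserves $r$ up to a phase. It therefore does not change the weighted graph.

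(3) The first claim is Lemma \ref{LemTri}, combined with \cite{DC4} and \cite{DC5}. If $q<1/2$, choose $t\geq1$ with $t+t^{-1}<q^{-1}$. Attach a tail to a vertex carrying two loops of weights $t^{\pm1}$. Then $w_0>q$, so the tail is absorbing. Different values of $t$ give different graphs.
\end{proof}

\section{Signatures}

We return to a general $G$, with maximal torus $T$. Let $N$ be a Galois co-object for $G_q$, and let $H$ be an $N$-corepresentation of finite length. In this section $\cB$ denotes the core of $B(H)$. Choose a faithful normal invariant state $\omega=\Tr(\rho\,\cdot\,)$.

The action of $T$ on $B(H)$ is implemented by a unitary representation commuting with $\rho$. It is unique up to a character, and it defines the operators $K_i$ up to positive scalars. Let $H^0$ be the algebraic sum of the joint eigenspaces of $T$ and $\rho$. These eigenspaces are finite-dimensional. We call an operator \emph{homogeneous} if it is an eigenvector for conjugation by $T$ and by the $\rho^{it}$. The algebra $\cB$ is spanned by homogeneous elements, so it preserves $H^0$.

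A homogeneous operator of finite rank is a $\sigma$-weak limit of elements of $\cB$ of the same degree. Restricted to finitely many eigenspaces, the operators of that degree form a finite-dimensional space, so there the limit is attained. It follows that
\begin{equation}\label{Schur}
\text{$H^0$ is a simple $\cB$-module, and its endomorphisms are scalars.}
\end{equation}

Now restrict the coaction to the subgroup $SU_{q_i}(2)$ of the root $\alpha_i$. It is implemented by a Galois co-object for this subgroup. The graph of this co-object has an absorbing tail; we denote the corresponding constant $b$ by $b_i$.

The fixed point algebra $\mathcal{F}_i$ of the restricted coaction is atomic, and is preserved by $T$ and $\sigma$. Its elements commuting with $\rho$ form a product of matrix algebras, on each of which $T$ acts. So we can write $1=\sum_\nu p_\nu$ with minimal projections $p_\nu\in\mathcal{F}_i$ commuting with $T$ and $\rho$. We call the spaces $p_\nu H$ the \emph{$i$-blocks}. Each of them is one of the spaces $H_j$ of Section 2, and $\rho$ restricts to a multiple of $\rho_j$ on it. Every vector of $H^0$ meets only finitely many $i$-blocks.

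\begin{Prop}\label{PropInf} There are unique operators $E_i,F_i$ on $H^0$, of weights $\pm\alpha_i$, such that
\begin{equation}\label{impl}
E_i\act y=E_iy-(K_i\act y)E_i,\qquad F_i\act y=F_iy-(K_i\act y)F_i\qquad (y\in\cB).
\end{equation}
They satisfy $\rho F_i=q_i^2F_i\rho$, and together with the $K_i$ they define a $^*$-representation of $U_q(+,\epsilon)$ for some real vector $\epsilon$. The sign of $\epsilon_i$ is that of $-b_i$.
\end{Prop}

\begin{proof} \emph{Existence in rank one.} Use the notation of Section 2, with the full linking algebra, and let $\partial$ be $E\act$ or $F\act$. Choose polynomials $P_n$ converging uniformly to $1$ on a complex neighbourhood of $0$, and to $0$ on a neighbourhood of the rest of the spectrum of $y_m$. Apply the holomorphic functional calculus to the matrix
$\left(\begin{smallmatrix}y_m&\partial y_m\\0&y_m\end{smallmatrix}\right)$.
We find that $P_n(y_m)\to e_m$, and that $\partial P_n(y_m)$ converges in norm to an element $e'$. Put
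\[\hat\partial(y\xi_m)=(\partial y)\xi_m+(K\act y)e'\xi_m,\qquad y=y1_m.\]
To see that this is well defined, suppose $y\xi_m=0$. Then $yP_n(y_m)\to0$, while $\partial(yP_n(y_m))$ tends to $u=(\partial y)e_m+(K\act y)e'$. Invariance gives $\omega(x\,\partial y')=-\omega(\partial(K^{-1}\act x)\,y')$ for all $x,y'$ in the linking algebra. Hence $\omega(xu)=0$ for all $x$, and $u=0$.

By construction $\hat\partial$ satisfies \eqref{impl}. It is homogeneous of the same degree as $\partial$. By \eqref{KMS}, this means that it multiplies the eigenvalues of $\rho$ by $q^{-2}$ for $E$, and by $q^{2}$ for $F$.

\emph{Existence and uniqueness in general.} Define $E_i$ and $F_i$ on each $i$-block by the rank one construction. For $y\in\cB$, the elements $p_\nu yp_{\nu'}$ lie in the rank one linking algebra. So \eqref{impl} holds. By \eqref{Schur}, two solutions of either equation in \eqref{impl} differ by a multiple of $K_i$. Our solutions are therefore the only ones which are homogeneous of non-zero degree for $\rho$. It follows that they have weights $\pm\alpha_i$, and that they are the only solutions with these weights. Taking adjoints in \eqref{impl} gives $F_i=E_i^*$.

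\emph{Relations.} Consider the element
\[r_{ij}=E_iF_j-q^{-(\alpha_i,\alpha_j)}F_jE_i-\delta_{ij}c_i(1-K_i^2).\]
It is skew-primitive, with $\Delta(r_{ij})=r_{ij}\otimes1+K_iK_j\otimes r_{ij}$, and it acts as zero on $\cB$. So as an operator on $H^0$ it satisfies $r_{ij}y=(K_iK_j\act y)r_{ij}$. By \eqref{Schur} it is a multiple of $K_iK_j$. For $i\neq j$ its weight is non-zero, so it vanishes. The same argument gives the Serre relations. For $i=j$ we obtain \eqref{eqU}, with $\epsilon'_i=1$ and a real number $\epsilon_i$.

\emph{The sign.} By uniqueness, the operators are compatible with direct sums. So we may enlarge $H$, and then compute in rank one, with $q$ and $b$ standing for $q_i$ and $b_i$. If $\epsilon\leq0$, then $EF\geq (q^{-1}-q)^{-1}$ and $F$ is injective. For $b<0$ the blocks are finite-dimensional, so $\epsilon>0$.

Let $b\geq0$ and $m\geq 3$. By Lemma \ref{LemFar}, $E$ annihilates $\xi_m$ and $\xi_{m-1}$, and $F\xi_m$ is a multiple of $D_m^*\xi_{m-1}$. From $E\act R_f=q^{1/2}S_f$ and \eqref{AD} we get
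\[ED_m^*\xi_{m-1}=\pm w_{m-1}^{-1/2}\xi_m,\qquad \|D_m^*\xi_{m-1}\|^2=1-q/w_{m-1}.\]
Therefore
\[\|F\xi_m\|^2=\frac1{w_{m-1}-q}=\frac{1+(b/a)q^{2m-2}}{q^{-1}-q}.\]
Comparing with \eqref{eqU}, we see that $\epsilon K^2$ has the eigenvalue $-(b/a)q^{2m-2}$ on $\xi_m$.
\end{proof}

After rescaling the $K_i$ by positive constants, we have $\epsilon_i\in\{1,0,-1\}$. The resulting vector depends only on $N$. This is the signature.

\begin{proof}[Proof (of Theorem \ref{ThB}.1).] Suppose that $\epsilon_i=-1$, $\epsilon_j\neq0$ and that $k=-a_{ij}$ is odd. In particular $i\neq j$ and $k\geq 1$. Tensoring with a suitable corepresentation of $G_q$, we may assume that one of the $i$-blocks is $pH=H_m$ with $m>2k$. We use Lemma \ref{LemFar} for this block, with parameter $q_i$, and write $z=z_m$. Note that $b_i>0$. Below, $V_l$ refers to $SU_{q_i}(2)$.

\emph{Step 1. If $p_\nu\neq p$, then $p_\nu F_jp$ and $pF_jp_\nu$ lie in the $V_k$-isotypical part of the rank one linking algebra.}

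The elements of $\mathcal F_i$ commuting with $T$ and $\rho$ form a product of matrix algebras. The conditional expectation onto this product is normal and preserves $\cB$. So its intersection with $\cB$ is $\sigma$-weakly dense in it, and maps onto every finite subproduct. Hence there is $y\in\cB\cap\mathcal F_i$ of weight zero with $yp=py=p$ and $yp_\nu=p_\nu y=0$. By \eqref{impl},
\[p_\nu F_jp=p_\nu(F_j\act y)p,\qquad pF_jp_\nu=-p(F_j\act y)p_\nu.\]
The element $F_j\act y$ has $\alpha_i^\vee$-weight $k$ and is annihilated by $E_i$. This proves the claim.

\emph{Step 2. Compression.} Put $Z=pF_jp$. Compressing \eqref{eqU} by $p$, we get
\begin{equation}\label{compr}
Z^*Z-q_j^{-2}ZZ^*+C=c_j(1-\epsilon_jK_j^2)\qquad\text{on }pH^0,
\end{equation}
where $C$ is the sum over $p_\nu\neq p$ of the elements
\[(p_\nu F_jp)^*(p_\nu F_jp)-q_j^{-2}(pF_jp_\nu)(pF_jp_\nu)^*.\]
By Step 1 and Lemma \ref{LemFar}.4, each of these is a polynomial in $z$ of degree at most $k$. Only finitely many of them are non-zero on $\eta_0,\ldots,\eta_k$, and the others then vanish identically. So $C$ is also such a polynomial.

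\emph{Step 3. Computation of $C$.} The torus $T$ normalizes the action of $SU_{q_i}(2)$ on $B(pH)$, so it preserves the unique copy of $V_2$ there. The weight zero line of this copy is spanned by the self-adjoint element $z-\omega(z)\omega(p)^{-1}p$. Since $T$ is connected, it fixes $z$. The element $L_m$ is a multiple of $E_i\act z$, and so it has weight $\alpha_i$.

Thus $\eta_n$ has weight $\mu-n\alpha_i$ for some $\mu$, and the eigenvalue of $K_j^2$ on $\eta_n$ is proportional to $q_i^{2nk}$. By Lemma \ref{LemFar}.1, there is $\kappa>0$ such that
\[K_j^2=\kappa z^k\qquad\text{on }H_m^+.\]
For $n\leq k$, the vectors $Z\eta_n$ and $Z^*\eta_n$ have $\alpha_i^\vee$-weight at least $m-3k>-m$. They therefore lie in $H_m^+$. But their weights $\mu-n\alpha_i\mp\alpha_j$ do not occur in $H_m^+$, so they are zero. Evaluating \eqref{compr} on $\eta_0,\ldots,\eta_k$ now gives $C=c_j(1-\epsilon_j\kappa z^k)$. Hence
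\begin{equation}\label{Theta}
Z^*Z-q_j^{-2}ZZ^*=-c_j\epsilon_j\Theta,\qquad\text{where } \Theta=K_j^2-\kappa z^k.
\end{equation}
The operator $\Theta$ vanishes on $H_m^+$. On the orthogonal complement we have $z\leq0$, and so $\Theta\geq K_j^2>0$ because $k$ is odd. By Lemma \ref{LemFar}.3 this complement is non-zero.

\emph{Step 4. A trace argument.} Choose a joint eigenspace of $T$ and $\rho$ in $pH$ on which $\Theta\neq0$, say with weight $\mu'$ and eigenvalue $\lambda$. Let $\mathscr S$ be the sum over $s\in\mathbb Z$ of the joint eigenspaces in $pH$ with weight $\mu'-s\alpha_j$ and eigenvalue $q_j^{2s}\lambda$. These eigenspaces vanish for $s\ll0$, as $\rho$ is bounded. They vanish for $s\gg0$, as the $\alpha_i^\vee$-weights of $pH$ are bounded above.

So $\mathscr S$ is finite-dimensional, and it is invariant under $Z$, $Z^*$ and $\Theta$. Since $\rho Z=q_j^2Z\rho$, we have
\[\Tr_{\mathscr S}\big(\rho(Z^*Z-q_j^{-2}ZZ^*)\big)=0.\]
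On the other hand $\Tr_{\mathscr S}(\rho\,\Theta)>0$. As $\epsilon_j\neq0$, this contradicts \eqref{Theta}.
\end{proof}

\section{Quantum de Sitter groups}

Let $G=Spin(2n+1)$. We follow the idea of \cite{DC5}, which is the case $n=1$, and pass to the even part of a quantum sphere.

We recall the following from \cite{FRT} and \cite{HL}. Let $t<1$ be the square of the parameter $q_i$ of the short simple root. The quantum Euclidean sphere $S_q^{2n}$ is the $^*$-algebra generated by $x_0=x_0^*,x_1,\ldots,x_n$, with relations
\[x_jx_i=t\,x_ix_j\ \ (i<j),\qquad x_jx_i^*=t\,x_i^*x_j\ \ (i\neq j),\qquad x_ix_i^*-x_i^*x_i=(1-t^2)s_{i-1}\ \ (i\geq1),\]
and $s_n=1$. Here $s_i=x_0^2+x_1^*x_1+\cdots+x_i^*x_i$. This algebra carries a multiplicity free ergodic coaction of $G_q$, which commutes with the antipodal automorphism $x_i\mapsto-x_i$. The generators and their adjoints form a weight basis of the vector representation. The element $x_0$ has weight zero, the other weights are the short roots, and $x_1$ and $x_1^*$ belong to the short simple root and its negative.

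Every $^*$-representation in which $x_0$ is injective is a direct sum of copies of two irreducible representations $\pi_\pm$ on $\ell^2(\mathbb{N}^n)$. In these, $\pi_\pm(x_0)$ is diagonal with eigenvalues $\pm t^{k_1+\cdots+k_n}$.

\begin{Prop}\label{PropRP} The even part $\cB$ of $S_q^{2n}$ is the core of an ergodic coaction on $B(H)$, where $H=\ell^2(\mathbb N^n)$. The signature of its Galois co-object is $-1$ at the short simple root and $1$ elsewhere.
\end{Prop}

\begin{proof} Let $\omega$ be the invariant state of the sphere. The vector representation has multiplicity one, and $x_0$ is self-adjoint. So the modular group acts on this representation through the one-parameter subgroup of $T$ given by the sum of the positive roots (\cite{BDV}). In particular, each $x_j$ with $j\geq1$ is an eigenvector of $\sigma$ with non-trivial eigenvalue.

In the von Neumann completion, the kernel projection $c$ of $x_0$ is central. The element $cx_1$ is normal. The KMS condition gives $\omega(cx_1^*x_1)=\kappa\,\omega(cx_1x_1^*)$ with $\kappa\neq1$, so $cx_1=0$. Then $cx_2$ is normal, and continuing in this way we find $c=cs_n=0$.

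The antipodal automorphism preserves $\omega$ and exchanges $\pi_+$ and $\pi_-$. So the completion is $B(H)\oplus B(H)$, and its even part is the diagonal copy of $B(H)$.

If $\alpha_i$ is long, then $F_i\act x_0=0$. So the operator $F_i$ commutes with $x_0^2$, whose eigenspaces are finite-dimensional. As $F_i$ has non-zero weight, it is not injective. Hence $\epsilon_i=1$.

If $\alpha_i$ is short, then $x_2,\ldots,x_n$ are invariant under $SU_{q_i}(2)$, and so is $s_1$. The eigenspace $\{s_1=1\}$ is a copy of $\ell^2(\mathbb N)$. On it, $x_0$ and $x_1$ satisfy the relations of the equatorial Podle\'s sphere, whose even part acts irreducibly. So this eigenspace is an $i$-block, and it carries the coaction on the quantum projective plane. Its graph is $D_\infty$ (\cite{DY2}). Hence $b_i>0$ and $\epsilon_i=-1$.
\end{proof}

Let $N$ be this Galois co-object, $\epsilon$ its signature, $\cG$ the $N$-corepresentation on $H$, and $(P,\Delta_P)$ the reflection. The compact roots for $\epsilon$ are the long roots, so $U_q(\epsilon,\epsilon)=U_q(\mathfrak{so}(2n,1))$.

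Let $U\in P\bar\otimes B(\sK)$ be a unitary corepresentation of $P$. Then $U_{13}\cG_{12}$ is an $N$-corepresentation on $\tilde H=H\otimes\sK$, and the map $y\mapsto y\otimes1$ is equivariant. Let $\tilde H^0$ be the union of the spaces $(H')^0$ over all subcorepresentations $H'\subseteq\tilde H$ of finite length. By Proposition \ref{PropInf}, it carries a $^*$-representation of $U_q(+,\epsilon)$, whose generators we denote by $\tilde E_i,\tilde F_i,\tilde K_i$. Let $\mathscr D$ be the domain of the closure of this representation.

\begin{Prop}\label{PropDiff} There are a dense subspace $\sK^\infty\subseteq\sK$ and a unique $^*$-representation of $U_q(\mathfrak{so}(2n,1))$ on it, with generators $E_i^U,F_i^U,K_i^U$, such that $H^0\odot\sK^\infty$ is an invariant subspace of $\mathscr D$ on which
\[\tilde E_i=E_i\otimes1+K_i\otimes E_i^U,\qquad \tilde F_i=F_i\otimes1+K_i\otimes F_i^U,\qquad \tilde K_i=K_i\otimes K_i^U.\]
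\end{Prop}

\begin{proof} For $y\in\cB$, the operator $y\otimes1$ is a coefficient of an intertwiner $W\otimes\tilde H\to\tilde H$ with $W$ finite-dimensional. So it preserves $\tilde H^0$, and by \eqref{impl},
\begin{equation}\label{cov}
\tilde E_i(y\otimes1)=(E_i\act y)\otimes1+((K_i\act y)\otimes1)\tilde E_i.
\end{equation}
There are similar formulas for $\tilde F_i$ and $\tilde K_i$.

The element $x_0^2$ has the simple isolated eigenvalue $1$. Let $\xi$ be a unit eigenvector and $e$ the spectral projection, and write $e=\lim_k P_k(x_0^2)$ as in Proposition \ref{PropInf}. For any monomial $u$ in the generators, the map $y\mapsto u\act y$ is an entry of a homomorphism from $\cB$ to triangular matrices, whose diagonal entries send $x_0^2$ to itself. So $u\act P_k(x_0^2)$ converges in norm.

It follows that $e\otimes1$ preserves $\mathscr D$, and that \eqref{cov} holds on $\mathscr D$ for $y=e$. Here $E_i\act e$ is the finite rank operator given by \eqref{impl}. The same is then true for all $y$ in the span $\mathcal R$ of $\cB e\cB$. By \eqref{Schur}, $\mathcal R$ is spanned by the rank one operators between vectors of $H^0$.

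Put $\sK^\infty=\{\zeta\mid\xi\otimes\zeta\in\mathscr D\}$. This space is dense, and $H^0\odot\sK^\infty$ is the span of $(\mathcal R\otimes1)\mathscr D$. By \eqref{cov} this span is invariant. On it, the operator $(K_i^{-1}\otimes1)(\tilde E_i-E_i\otimes1)$ commutes with $\mathcal R\otimes1$. So it has the form $1\otimes E_i^U$. We obtain $F_i^U$ and $K_i^U$ in the same way.

The relations now follow by substitution. For example,
\[\tilde E_i\tilde F_i-q_i^{-2}\tilde F_i\tilde E_i=c_i(1-\epsilon_iK_i^2)\otimes1+K_i^2\otimes(E_i^UF_i^U-q_i^{-2}F_i^UE_i^U).\]
The left side equals $c_i(1-\epsilon_iK_i^2\otimes(K_i^U)^2)$. Hence
\[E_i^UF_i^U-q_i^{-2}F_i^UE_i^U=c_i\epsilon_i(1-(K_i^U)^2).\]
The remaining relations are treated identically, since they are given by skew-primitive elements of non-zero weight.
\end{proof}

\emph{Remark:} Every $N$-corepresentation $H'$ is contained in some $H\otimes\sK$, so the representations obtained here are far from trivial. Indeed, $\mathscr{L}^2(B(H),\omega)$ is an ordinary corepresentation containing an invariant vector. So the $N$-corepresentation $\tilde\cG$ on $\mathscr{L}^2(B(H),\omega)\otimes H'$ contains $H'$. It also implements $\alpha$ on the left copy of $B(H)$. Writing its Hilbert space as $H\otimes\sK$, we see that $\tilde\cG\,\cG_{12}^*$ commutes with $B(H)$. It is therefore of the form $U_{13}$ for a corepresentation $U$ of $P$.

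\begin{proof}[Proof (of Theorem \ref{ThB}, concluded).] The reflection $P$ is a locally compact quantum group by \cite{DC1}, and it is not compact because $H$ is infinite-dimensional. So the second part follows from Propositions \ref{PropRP} and \ref{PropDiff}.

Finally, let $\epsilon$ be a signature without zero entries, and suppose $\epsilon_i=-1$. By the first part, all $a_{ij}$ are even. In a connected Dynkin diagram this happens only at the short simple root of $B_n$, where we include $B_1=A_1$ and $B_2=C_2$. So $\epsilon$ is the signature of $\mathfrak{so}(2n,1)$.
\end{proof}

\end{document}
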